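\documentclass[journal,10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}

\title{Adaptive Coding for Two-Way Channels:\\ A Single Finite Channel with an Uncomputable Capacity Region}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

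\begin{abstract}
We determine how complicated the capacity region of one fixed discrete memoryless two-way channel can be. Consider the dominant face of the region, on which the sum rate is maximal. We show that its end point can be placed at a prescribed real number, up to an explicit shift, if and only if that number belongs to the class $\Pi_2$ of the arithmetical hierarchy. Hence there is a single two-way channel, with finite alphabets and rational transition probabilities, whose capacity region no algorithm can approximate. No single-letter or finite-letter formula describes this region, even if the formula and its auxiliary alphabets are chosen for this channel alone. Shannon's limiting expression converges to it at no computable speed. For another fixed channel, achievability of a rate pair is undecidable even with an oracle for the halting problem. The same conclusions hold for the two-way wiretap channel with adaptive codes, under joint or individual and under strong or weak secrecy. The main tool is an exact converse, which shows that every code approaching the sum capacity of our channels must be organized by permutations of the time indices.
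\end{abstract}

\section{Introduction}
\subsection{Two-way channel}
In a two-way channel (TWC), two users exchange messages over a common memoryless channel, and each may adapt its input to what it has received. Shannon \cite{Sh} introduced the model in 1961. He gave single-letter inner and outer bounds and a limiting expression for the capacity region. His inner bound is what non-adaptive codes achieve. Dueck \cite{Du} and Schalkwijk \cite{Sc} showed that adaptive codes can do better. Improved inner bounds \cite{Han} and outer bounds \cite{ZBS,HW} followed, as did conditions under which adaptation is useless \cite{WSAL}. A finite formula for the capacity region has been found only for special classes.

\subsection{Two-way wiretap channel (preceding studies)}
The two-way wiretap channel (TW-WC) adds an external eavesdropper \cite{TY}. Its known inner bounds combine cooperative jamming and key exchange \cite{GKYG,PB}, and feedback can be very useful \cite{HY}. Hayashi and Chen \cite{HC} derived inner bounds and exponents for non-adaptive codes under strong secrecy, with converses for certain additive channels. They later separated adaptive from non-adaptive coding under one-sided secrecy \cite{HC2}. As \cite[Remark 1]{HC} points out, a general converse for the TW-WC would contain a solution of Shannon's problem. This paper shows that no tight converse of the usual kind exists.

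\subsection{Computability of capacities (preceding studies)}
K\"orner \cite{Ko} asked what a single-letter characterization is and when one exists. Negative results on computability are known for finite-state channels \cite{EP,BSP}, for solvability of network coding \cite{Li1}, and for an entangled capacity \cite{Me}. On the other hand, Li \cite{Li2} showed that many capacity regions have first-order descriptions if quantifiers over random variables with unbounded alphabets may alternate.

The absence of one algorithm for a whole family of channels leaves open that each channel has a finite formula of its own. Excluding this requires a single channel, and hence a converse with no error term. In symbolic dynamics, Hochman and Meyerovitch \cite{HM} obtained a result of this type by characterizing the entropies of two-dimensional shifts of finite type. Their theorem is the model for ours.

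\subsection{Two-way channel with or without secrecy (our contributions)}
We characterize the numbers that occur as end points of the dominant face (Theorem \ref{T1}). As a consequence, we obtain one finite channel whose capacity region is not computable (Corollary \ref{C1}). We know of no earlier two-way channel with this property.

The proof has two parts. Theorem \ref{T2} converts any finite set of local rules on colored graphs into a TWC whose dominant face is exactly an affine image of the set of color densities that the rules permit. As in Dueck's example, one part of the channel creates correlation that another part uses. The converse starts from two balance inequalities in the spirit of dependence balance \cite{HW} and of the monotones of secure computation \cite{WW,PP}. From them we recover permutations of the time indices from an arbitrary adaptive code. Theorem \ref{T3} then designs local rules with any prescribed $\Pi_2$ maximal density.

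We use three results from the literature, stated as Facts \ref{F1}--\ref{F3}: a theorem of Friedgut--Kalai--Naor type \cite{FKN,ADFS}, the undecidability theorem behind the refutation of the Aldous--Lyons conjecture \cite{BCLV,BCV}, and the simulation of effective subshifts by tilings \cite{DRS,AS}.

\subsection{Outline}
Section \ref{S2} gives the model and the results. Section \ref{S3} constructs the channel and proves the direct part of Theorem \ref{T2}. Section \ref{S4} proves its converse part. Section \ref{S5} proves Theorem \ref{T3}, and Section \ref{S6} concludes.

\section{Channel model and main results}\label{S2}
\subsection{Formulation}
A TWC is a conditional distribution $W=P_{Y_1Y_2|X_1X_2}$ on finite alphabets. Logarithms are binary. The messages $M_1,M_2$ are independent and uniform, with rates $R_1,R_2$. User $i$ chooses $X_{i,t}$ from $M_i$, $Y_i^{t-1}$ and private randomness, and finally decodes the other message from everything it holds. The capacity region $\cC(W)$ is the closed set of rate pairs achievable with vanishing average error probability. Fixing the private randomness to its best value shows that deterministic encoders suffice. The \emph{dominant face} is the set of points of $\cC(W)$ at which $R_1+R_2$ is maximal.

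Let $\mathcal R_n(W)$ be the set of nonnegative pairs with
\[
nR_1\le I(M_1;Y_2^n|M_2),\qquad nR_2\le I(M_2;Y_1^n|M_1)
\]
for some independent random $n$-step strategies $M_1,M_2$. Shannon's limiting expression \cite{Sh} states that $\cC(W)$ is the closure of $\bigcup_n\mathcal R_n(W)$.

A TW-WC has a further output $Z$. Following \cite{HC}, its adaptive secrecy capacity regions are indexed by joint or individual secrecy, strong or weak secrecy, and the type of decoder. A decoder of the second type uses only the user's own inputs and outputs.

\subsection{Capacity region}
A real number $\alpha$ is a \emph{$\Pi_2$ number} \cite{ZW} if an algorithm produces Turing machines $\sT_{k,r}$, for $k\ge1$ and rational $r\ge0$, such that
\begin{equation}\label{pi2}
r\le\alpha\iff \sT_{k,r}\text{ halts for every }k .
\end{equation}

\begin{theorem}\label{T1}
For $\alpha\in[0,1]$, the following are equivalent.
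\begin{enumerate}
\item $\alpha$ is a $\Pi_2$ number.
\item There are a TWC with finite alphabets and rational transition probabilities, and integers $A,D$, such that with $B=2\log D$ the dominant face is
\begin{equation}\label{face}
\{(A-\rho,\;B+\rho):0\le\rho\le\alpha\}.
\end{equation}
\end{enumerate}
Moreover, in this case the channel can be chosen so that the TW-WC obtained by adding a constant output $Z$ has the dominant face \eqref{face} in each of its adaptive secrecy capacity regions.
\end{theorem}

A \emph{finite-letter formula} is a description of the form
\[
\{(R_1,R_2):\text{ there is }P\text{ with }F_i(P,R_1,R_2)\ge0\text{ for }i=1,\dots,s\},
\]
where $P$ ranges over the distributions on some finite set and the $F_i$ are computable continuous functions. For example, each $F_i$ may be a rational polynomial in the rates, the entries of $P$ and the entropies of its marginals. This covers any fixed number of channel uses, any finite auxiliary alphabets, Markov and stationarity conditions, and time sharing.

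\begin{corollary}\label{C1}
There is one finite TWC $W$ with rational transition probabilities such that:
\begin{enumerate}
\item no algorithm, given $\epsilon>0$, outputs a polygon within distance $\epsilon$ of $\cC(W)$;
\item $\cC(W)$ has no finite-letter formula;
\item for every computable sequence $\epsilon_n\to0$, the distance from $\mathcal R_n(W)$ to $\cC(W)$ exceeds $\epsilon_n$ for infinitely many $n$.
\end{enumerate}
Statements 1) and 2) also hold for every adaptive secrecy capacity region of one finite TW-WC. Distances are Hausdorff distances.
\end{corollary}
\begin{IEEEproof}
Let $\alpha=\sum4^{-e}$, summed over the indices $e\ge1$ of halting machines. It is the limit of an increasing computable sequence, so it is a $\Pi_2$ number. It is not computable, so the set of rationals $r>\alpha$ is not recursively enumerable. Take $W$ from Theorem \ref{T1}. Then the rationals $r\ge0$ for which $(A-r,B+r)$ is not achievable cannot be enumerated.

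An algorithm as in 1) would enumerate them, since the region is closed. So would a finite-letter formula, since non-membership means $\max_P\min_iF_i<0$ and this maximum is computable. Each $\mathcal R_n(W)$ can be approximated by an algorithm, so 3) follows from 1). The first two arguments also apply to the secrecy regions, which lie in $\cC(W)$ and contain \eqref{face}.
\end{IEEEproof}

\begin{corollary}\label{C2}
For some fixed finite TWC, no algorithm with an oracle for the halting problem decides, given a rational $r$, whether $(A-r,B+r)$ is achievable.
\end{corollary}
\begin{IEEEproof}
Let $\alpha=\sum4^{-e}$, summed over the machines $e\ge1$ that halt on every input. Let $\alpha_k$ be the same sum over the machines that halt on the first $k$ inputs. Then $\alpha_k\downarrow\alpha$, and the condition $\alpha_k>r-1/k$ is a halting condition. So $\alpha$ is a $\Pi_2$ number. Comparing rationals with $\alpha$ yields its base-4 digits. These decide totality, which is not decidable with a halting oracle.
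\end{IEEEproof}

\subsection{Local systems}
A \emph{local system} $\Sigma$ consists of:
\begin{itemize}
\item a finite set $\cA$ of generators of a free group;
\item a finite set $\cW$ of reduced words, containing the empty word $1$ and closed under deleting the leftmost letter;
\item a finite set $\sC$ of colors, with a subset of \emph{marked} colors;
\item a set $\cP\subseteq\sC^{\cW}$ of allowed patterns, and a set $E(c)\subseteq\cW$ for each color $c$.
\end{itemize}
A \emph{model} is an action of the free group on a nonempty finite set $X$ together with a coloring $\gamma:X\to\sC$. A point $x$ is \emph{good} if $(\gamma(wx))_{w\in\cW}\in\cP$ and $wx=x$ for all $w\in E(\gamma(x))$. The \emph{defect} of the model is the fraction of points that are not good. Its \emph{density} is the fraction of points with a marked color. Let $\Spec(\Sigma)$ be the set of limits of densities along sequences of models whose defect tends to zero.

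\begin{theorem}\label{T2}
For every local system $\Sigma$ there are a finite TWC $W_\Sigma$ with rational transition probabilities and integers $A,D$ with the following properties, where $B=2\log D$. Every achievable pair satisfies $R_1+R_2\le A+B$, and
\[
(A-2\delta,\;B+2\delta)\in\cC(W_\Sigma)\iff\delta\in\Spec(\Sigma).
\]
These pairs are approached by zero-error codes with decoders of the second type.
\end{theorem}

\begin{theorem}\label{T3}
For every $\Pi_2$ number $\alpha\in[0,1]$ there is a local system with $\Spec(\Sigma)=[0,\alpha/2]$.
\end{theorem}

\begin{IEEEproof}[Proof of Theorem \ref{T1}]
Theorems \ref{T2} and \ref{T3} show that 1) implies 2). They also give the last statement, because secrecy is automatic when $Z$ is constant. Conversely, assume 2) and let $r\in[0,1]$ be rational. By the limiting expression, $r\le\alpha$ holds if and only if, for every $k$, some strategies with rational probabilities have rates exceeding $A-r-1/k$ and $B+r-1/k$. Let $\sT_{k,r}$ search for such strategies. For $r>1$, let it run forever.
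\end{IEEEproof}

\section{Proof of Theorem \ref{T2}: construction and direct part}\label{S3}
The channel is assembled from \emph{links}. A link has a size $q$ and two stages. In the first stage, User 1 offers a list of $q$ bits and User 2 privately receives one entry of its choice. In the second stage, User 1 offers another list. User 2 must supply the entry at a prescribed position, and then receives the other entries. The natural way to pass the second stage is to reuse a list from an earlier first stage. Such reuse defines a permutation of the time indices, and we impose the rules of $\Sigma$ on these permutations.

\subsection{The channel}
Identify $\sC$ with $\{0,\dots,C-1\}$, where we may assume $C\ge2$. Add a symbol $\star$, and put $\cA^+=\cA\cup\{\star\}$. There are two classes of links, and all sizes $q_r$ are distinct.
\begin{itemize}
\item The \emph{small} links are $r=(w,d,\nu)$ with $w\in\cW$, $d\in\cA^+\cup\{\col\}$ and $\nu\in\{0,1\}$. Their sizes exceed $\max\{C,7\}$. Let $m$ be the product of these sizes.
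\item The \emph{large} links are $\hat a$ for $a\in\cA^+$, and $w$ and $w'$ for $w\in\cW$. The sizes $q_{\hat a}$ and $q_w$ are multiples of $4m$, and $q_{w'}=q_w+1$.
\end{itemize}
Let $D$ be the product of the large sizes, and put $A=3+\sum_rq_r$ and $B=2\log D$. We identify $\ZZ_q$ with $\{0,\dots,q-1\}$.

Divide $[0,1)$ into $4m$ equal intervals. Give the $k$-th interval from the left and the $k$-th from the right the $k$-th element of $\ZZ_m\times\{0,1\}$ as their \emph{label}. The label of $z\in\ZZ_q$, for $q$ a multiple of $4m$, is the label of $z/q$. It is unchanged by $z\mapsto q-1-z$.

\emph{Input of User 1.} It consists of a color $c$, two lists $e_r,f_r\in\{0,1\}^{q_r}$ for each link, one test bit, and two extra bits.

\emph{Input of User 2.} It consists of a color $\tilde c$, a symbol $S=(S',S'')\in\ZZ_D^2$, an index $z_r\in\ZZ_{q_r}$ and a one-bit guess for each link, and two extra bits.

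User 2's input determines the \emph{data} $h_{\col}=\tilde c$ and $h_a=z_{\hat a}\bmod2$ for $a\in\cA^+$. With $(\xi,\eta)$ the label of $S'$, it also determines the prescribed positions
\begin{align*}
\theta_{\hat a}&=S''\bmod q_{\hat a},&
\theta_w&=\lfloor q_wS'/D\rfloor,\\
\theta_{w'}&=\lfloor(q_w+1)S'/D\rfloor,&
\theta_{(w,d,\nu)}&=(\xi+h_d\one[\eta=\nu])\bmod q_{(w,d,\nu)} .
\end{align*}
Note that $\theta_w$ has the same label as $S'$. Let $(\xi_w,\eta_w)$ be the label of $z_w$. User 2's input is \emph{legal} if there are numbers $h_{w,d}\in\sC$ such that:
\begin{itemize}
\item[(L1)] $z_{w'}\in\{z_w,z_w+1\}$ for all $w$;
\item[(L2)] $z_{(w,d,\nu)}=(\xi_w+h_{w,d}\one[\eta_w=\nu])\bmod q_{(w,d,\nu)}$ for all $w,d,\nu$;
\item[(L3)] $h_{u,a}=h_{v,\star}$ whenever $u,v\in\cW$, $a\in\cA$ and $v=au$;
\item[(L4)] $(h_{w,\col})_{w\in\cW}\in\cP$, and $\eta_w=\eta_1$ for all $w\in E(h_{1,\col})$.
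\end{itemize}

\emph{Output of User 1.} It is $S$, together with User 2's extra bits if $c$ is marked.

\emph{Output of User 2.} It is a bit string containing $e_r[z_r]$ and $(f_r[k])_{k\ne\theta_r}$ for each link, the test bit, and User 1's extra bits if $\tilde c$ is not marked. Its length is $A-2\cdot\one[\tilde c\text{ marked}]$. There are two exceptions.
\begin{itemize}
\item If the input is not legal, the test bit is replaced by a fair coin.
\item If $\tilde c\ne c$, or the guess for some link $r$ differs from $f_r[\theta_r]$, a \emph{failure} occurs. The whole string is then replaced by fair coins.
\end{itemize}

\subsection{Direct part}
Take a model $(X,\gamma)$, and let $\star$ act on $X$ as the identity. Index the channel uses by $(g,x)$, with rounds $g=1,\dots,G$ and $x\in X$. At $(g,x)$ both users enter the color $\gamma(x)$. User 2 enters a message symbol $S_{g,x}$, and we put $S_{g,x}=0$ for $g>G$.

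Let $\sigma_r$ be the action of $a$ for $r=\hat a$, and the action of $w$ for the links $w$, $w'$ and $(w,d,\nu)$. The users set
\[
z_r(g,x)=\theta_r(g+1,\sigma_rx),\qquad f_r(g+1,\sigma_rx)=e_r(g,x),
\]
with zero lists $f_r$ in the first round. The first equation defines the large indices first and then the small ones, so it is not circular. User 2 always knows the entry it must guess, and no failure occurs. It learns each list $e_r(g,x)$ with $g<G$ completely, one entry in round $g$ and the others in round $g+1$.

If $x$ is good, the input at $(g,x)$ is legal. Indeed, let $h_{w,d}$ be the datum $h_d$ at $(g+1,wx)$. Then (L1) and (L2) hold by construction. Both sides of (L3) equal the parity of $S''_{g+2,vx}$, and (L4) holds because $x$ is good.

User 1 puts message bits in the lists $e_r$, in the test bit at good points, and in the extra bits at unmarked points. User 2 also uses its extra bits at marked points. There are no errors, and the decoders are of the second type. As $G\to\infty$, the rates tend to
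\[
(A-\text{defect}-2\cdot\text{density},\;\;B+2\cdot\text{density}).
\]
This proves the direct part.

\section{Proof of Theorem \ref{T2}: converse part}\label{S4}
Section \ref{S4A} bounds the sum rate and lists the consequences of equality. Sections \ref{S4B} and \ref{S4C} show that different links cannot help each other. Section \ref{S4D} recovers a permutation from each link. Sections \ref{S4E} and \ref{S4F} assemble the permutations into a model.

For sequences indexed by the time $t\le n$, and possibly by a bounded further index, we write $a_t\approx b_t$ if $\sum\EE|a_t-b_t|=o(n)$, and $a_t\lesssim b_t$ if $\sum\EE(a_t-b_t)^+=o(n)$. Distributions are compared in total variation. An event depending on $t$ holds \emph{typically} if the expected number of times at which it fails is $o(n)$. All alphabets are fixed. Hence the inequalities of Fano and Pinsker, and the uniform continuity of entropy, can be applied at each time and averaged over $t$.

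\subsection{Consequences of equality}\label{S4A}
Consider deterministic codes with vanishing error probability. Let $\cF_t=\sigma(M_1,Y_1^t)$. User 1's input at time $t$ is $\cF_{t-1}$-measurable, and we call such variables \emph{predictable}. Fano's inequality and the chain rule give
\begin{align}
nR_1-o(n)&\le I(M_1;Y_2^n|M_2)\le\sum_t\EE[A-2\cdot\one[\tilde c_t\text{ marked}]-b_t],\label{r1}\\
nR_2-o(n)&\le\sum_t\big(H(S_t|\cF_{t-1})+2\Pr[c_t\text{ marked}]\big),\label{r2}
\end{align}
where $b_t$ is the number of fair coins in $Y_{2,t}$. Adding these inequalities, we obtain
\begin{equation}\label{sum}
n(R_1+R_2)\le n(A+B)-\sum_t\Pr[\text{failure or illegal input at }t]-\sum_t\big(B-H(S_t|\cF_{t-1})\big)+o(n).
\end{equation}
Hence $R_1+R_2\le A+B$. From now on, assume that the rates tend to $(A-2\delta,B+2\delta)$.

We split time $t$ into steps, each disclosing one item, in this order:
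\begin{enumerate}
\item the color $c_t$;
\item the entries $f_{t,r}[k]$, one at a time;
\item the test bit, and User 1's extra bits if $c_t$ is not marked;
\item the entries $e_{t,r}[k]$, one at a time;
\item the output $Y_{1,t}$.
\end{enumerate}
Let $K$ be the random set of $e$-entries $(t,r,z_{t,r})$. The \emph{extended view} $\sB$ of User 2 starts with $M_2$ and all the coins of the channel. It receives every item except the $e$-entries outside $K$, and it determines User 2's actual inputs and outputs. For a set $V$ of $e$-entries, the \emph{observer's view} $\sO^V$ receives every item except the $e$-entries outside $V$.

For an $f$-entry $j=(t,r,k)$ with value $f_j$, we write $\sB_j$ and $\sO^V_j$ for the views just before it is disclosed. The notation $j\in r$ means that $j$ belongs to link $r$.

\begin{lemma}\label{L1}
\begin{enumerate}
\item Typically there is no failure and the input is legal.
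\item The distribution of $S_t$ given $\cF_{t-1}$ is $\approx$ uniform.
\item $n^{-1}\sum_t\Pr[c_t\text{ marked}]\to\delta$.
\item For each link, $\sum_{j\in r}H(f_j|\sB_j)=n(q_r-1)+o(n)$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Statements 1) and 2) follow from \eqref{sum}. Then 3) follows from \eqref{r1} and \eqref{r2}.

By 1), $H(f_j|\sB_j)\lesssim\Pr[\theta_{t,r}\ne k]$, which gives the upper bound in 4). Next, $I(M_1;Y_2^n|M_2)$ is at most the sum of the entropies of the items received by $\sB$, each conditioned on the current $\sB$. The colors contribute $o(n)$, and step 5 contributes nothing. Step 3 contributes at most $n(3-2\delta)+o(n)$, and step 4 at most $n$ per link. Thus the $f$-entries contribute at least $n\sum_r(q_r-1)-o(n)$, and all the upper bounds are tight.
\end{IEEEproof}

\subsection{Balance inequalities}\label{S4B}
In this subsection, $V$ is fixed, or random and independent of the run of the code. A random $V$ is included in both views from the start. Put
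\[
H_j=H(f_j|\sO^V_j),\qquad J_j=H(f_j|\sO_j^V,\sB_j).
\]

\begin{lemma}\label{L2}
We have
\begin{align}
\sum_j(H_j-J_j)&\le\EE|K\setminus V|,\label{B1}\\
\sum_j\big(H(f_j|\sB_j)-J_j\big)&\le\EE|V\setminus K|.\label{B2}
\end{align}
\end{lemma}
\begin{IEEEproof}
We may fix $V$. Follow the nonnegative quantities $\Phi_0=I(M_1;\sB|\sO^V)$ and $\Phi_1=I(M_1;\sO^V|\sB)$, which start at zero.

An item $\zeta$ of steps 1--3 is a function of $M_1$ and the past outputs $Y_1$, and these outputs are in both views. Its disclosure decreases $\Phi_0$ by $I(\zeta;\sB|\sO^V)$ and $\Phi_1$ by $I(\zeta;\sO^V|\sB)$. For $\zeta=f_j$, these are the terms on the left of \eqref{B1} and \eqref{B2}.

Consider an $e$-entry $i$, with value $e_i$, and let $K_i=\one[i\in K]$, which is a function of $\sB$. If $i\notin V$, then $\Phi_1$ does not increase and $\Phi_0$ increases by $H(K_ie_i|\sB,\sO^V)\le\Pr[i\in K]$. If $i\in V$, then $\Phi_0$ does not increase and $\Phi_1$ increases by $H(e_i|\sB,\sO^V)-H(K_ie_i|\sB)\le\Pr[i\notin K]$.

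Finally, $Y_{1,t}$ is a function of $\sB$, so step 5 increases neither quantity.
\end{IEEEproof}

\subsection{Separation of the links}\label{S4C}
Call link $r$ \emph{fresh} if there is a filtration $\cF'_t\supseteq\cF_t$, generated by variables of the run, such that $\theta_{t,r}$ is $\cF'_t$-measurable and its distribution given $\cF'_{t-1}$ is $\approx$ uniform. By Lemma \ref{L1}, every large link is fresh with $\cF'=\cF$.

Suppose that an event $G_j\subseteq\{\theta_{t,r}=k\}$ is determined by User 2's input and satisfies $\Pr[G_j|\cF_{t-1}]\approx p_r$, a constant. On $G_j$, the entry $f_j$ typically equals User 2's guess. Moreover, $(f_j,\sO^V_j)$ is a function of $\cF_{t-1}$ and $V$, so it is nearly independent of $G_j$. Therefore
\begin{equation}\label{JH}
J_j\lesssim\Pr[G_j^c]\,H(f_j|\sO_j^V,G_j^c)\approx(1-p_r)H_j .
\end{equation}
For a fresh link we can take $G_j=\{\theta_{t,r}=k\}$ and $p_r=1/q_r$. For a small link $(w,d,\nu)$, fresh or not, we can take $G_j=\{\eta\ne\nu,\ \xi\equiv k\bmod q_r\}$ and $p_r=1/(2q_r)$.

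Let $V_q$ be the set of all $e$-entries of the links of size at most $q$.

\begin{lemma}\label{L3}
Assume that $q\ge2m$, or that all links are fresh. Then $H(f_j|\sO_j^{V_q})\approx0$ on every link of size at most $q$.
\end{lemma}
\begin{IEEEproof}
Call a link \emph{upper} if $q_r\le q$, and \emph{lower} otherwise. Choose $\tau$ with $1/(q+1)<\tau<1/q$. Under either assumption, \eqref{JH} holds with $p_r>\tau$ on the upper links and with $p_r=1/q_r<\tau$ on the lower links. For $V=V_q$, Lemmas \ref{L1} and \ref{L2} give
\[
\sum_j(H_j-J_j)\le\sum_{j\text{ lower}}p_r,\qquad\sum_jJ_j\ge\sum_{j\text{ lower}}(1-p_r)-o(n).
\]
Multiply the first inequality by $1-\tau$, and subtract $\tau$ times the second. After rearranging,
\[
\sum_{j\text{ upper}}(p_r-\tau)H_j+\sum_{j\text{ lower}}(\tau-p_r)(1-H_j)+\sum_j\big[(1-p_r)H_j-J_j\big]\le o(n).
\]
The second sum is nonnegative, and the third is at least $-o(n)$ by \eqref{JH}. So the first sum is $o(n)$.
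\end{IEEEproof}

\subsection{Recovering a permutation from a link}\label{S4D}
In this subsection we fix a link $r$, and assume that $r$ is large or that all links are fresh. We drop the index $r$ and write $q=q_r\ge8$. Lemma \ref{L3} applies to both $q$ and $q-1$. From now on, $U$ and $V$ are sets of $e$-entries of link $r$ only, $K$ means its part on link $r$, and every observer also receives all the entries in $V_{q-1}$.

Let $U$ be independent of the run, and contain each entry with probability $u$. For $j=(t,k)$, define $\kappa_{t,k}(U)\in[0,1]$ as one minus the entropy of $f_j$ given the realized value of $\sO^U_j$. It is a function of $\cF_{t-1}$ and of the part of $U$ before time $t$.

We also use the observer for $V=U\cup K$. At step 4 of each time, this observer is told the current part of $V$, but not $U$ or $K$ separately. Define $\tilde\kappa_{t,k}$ in the same way from $\sO_j^V$. It is a function of $\cF_{t-1}$ and $V$.

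\begin{lemma}\label{L4}
We have $\sum_{t,k}\EE\kappa_{t,k}(U)=uqn+o(n)$, and
\begin{equation}\label{kap}
\tilde\kappa_{t,k}\approx\one[\theta_t=k]+\one[\theta_t\ne k]\,\kappa_{t,k}(U).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Let $H_j,J_j$ refer to $\sO^U$. In \eqref{B2}, the links of smaller size use up their share of the right side, by Lemmas \ref{L1} and \ref{L3}. The terms of the links of larger size are nonnegative. Hence
\begin{equation}\label{low}
\sum_{j\in r}J_j\ge(1-u)(q-1)n-o(n).
\end{equation}

Next let $V$ be $U$ or $U\cup K$. Follow the entropy, given $\sO^V$, of the $e$-entries of link $r$ that have been offered so far and lie outside $V$. Each new entry outside $V$ increases it by at most one, and no other step increases it. These entries and $\sO^V$ together determine $\sO^{V_q}$. So, by Lemma \ref{L3}, the disclosure of $f_j$ for $j\in r$ decreases this entropy by $\gtrsim H(f_j|\sO^V_j)$. Therefore
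\begin{equation}\label{up}
\sum_{j\in r}H(f_j|\sO^V_j)\le\EE|V^c|+o(n).
\end{equation}

For $V=U$, the right side is $(1-u)qn+o(n)$. Comparing with \eqref{JH} and \eqref{low}, we find equality in all three relations. This gives the first claim. Equality in \eqref{JH} gives $I(f_j;\sB_j|\sO_j^U,\theta_t\ne k)\approx0$. Thus, on $\{\theta_t\ne k\}$, the distribution of $f_j$ given $(\sO_j^U,\sB_j)$ is $\approx$ its distribution given $\sO_j^U$. On $\{\theta_t=k\}$, it is $\approx$ a point mass.

For $V=U\cup K$, the right side of \eqref{up} is $(1-u)(q-1)n+o(n)$. The view $\sO^V$ is a function of $(\sO^U,\sB)$, so \eqref{low} gives $H(f_j|\sO_j^V)\approx J_j$. Hence the distributions of $f_j$ given $\sO^V_j$ and given $(\sO^U_j,\sB_j)$ are $\approx$ equal. This proves \eqref{kap}.
\end{IEEEproof}

We use the following form of the Friedgut--Kalai--Naor theorem \cite{FKN}, due to Alon, Dinur, Friedgut and Sudakov \cite{ADFS}.

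\begin{fact}\label{F1}
For every $q$ and $\epsilon>0$ there is $\epsilon'>0$ with the following property, for all $N$. If $F:\ZZ_q^N\to\{0,1\}$ has Fourier weight at most $\epsilon'$ on degrees greater than one, then $F$ agrees, outside a fraction $\epsilon$ of the inputs, with a function of one coordinate.
\end{fact}

\begin{lemma}\label{L5}
There are predictable times $\iota_t\le t$ and predictable permutations $\varphi_t$ of $\ZZ_q$ such that, typically, $z_{\iota_t}=\varphi_t(\theta_t)$ and $\iota_t\notin\{\iota_1,\dots,\iota_{t-1}\}$.
\end{lemma}
\begin{IEEEproof}
Let $U$ contain one uniformly random entry $U_t\in\ZZ_q$ at each time, independently over $t$. Let $V=U\cup K$, so that $V_t=\{z_t,U_t\}$.

\emph{Step 1: an entropy bound.} The channel $z\mapsto\{z,U_t\}$ is symmetric, and its capacity is $\log q-(1-1/q)$. Hence
\[
\sum_tI(\theta_t;V|\cF'_{t-1})\le I(\cF'_n;V)\le I(z^n;V)\le n(\log q-1+1/q).
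\]
By freshness,
\begin{equation}\label{ent}
\sum_tH(\theta_t|V,\cF'_{t-1})\ge n(1-1/q)-o(n).
\end{equation}

\emph{Step 2: $U$ determines exactly one entry of $f_t$.} Form a list containing each $k$ independently with probability $\tilde\kappa_{t,k}^2$. By \eqref{kap}, it can be coupled so as to be typically equal to $\Lambda_t\cup\{\theta_t\}$, where $\Lambda_t$ contains each $k$ with probability $\kappa_{t,k}(U)^2$. Given $\cF'_{t-1}$, the list $\Lambda_t$ is independent of $\theta_t$. Fano's inequality for lists gives
\[
H(\theta_t|V,\cF'_{t-1})\lesssim\EE\,\phi(|\Lambda_t|),\qquad\phi(l)=\frac lq\log l+\Big(1-\frac lq\Big)\log(l+1).
\]
Here $\phi(0)=0$, $\phi(1)=1-1/q\ge7/8$, and $\phi(l)\le\log(l+1)\le0.8\,l$ for $l\ge2$. So
\[
\phi(l)\le1-1/q+0.8(l-1)-0.07\cdot\one[l\ne1].
\]
By Lemma \ref{L4}, $\sum_t\EE|\Lambda_t|=n-\sum_{t,k}\EE[\kappa_{t,k}-\kappa_{t,k}^2]+o(n)$. Comparing with \eqref{ent}, we get $\kappa_{t,k}\approx\kappa_{t,k}^2$, and typically $|\Lambda_t|=1$. Thus there is a predictable function $\Gamma_t:\ZZ_q^{t-1}\to\ZZ_q$ with
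\[
\kappa_{t,k}(U)\approx\one[\Gamma_t(U)=k].
\]
By \eqref{kap}, the unordered pair $\{\theta_t,\Gamma_t(U)\}$ can typically be computed from $V$ and $\cF_{t-1}$. If $\theta$ is uniform and independent of $\Gamma$, then $H(\theta|\{\theta,\Gamma\})\le1-1/q$, with equality only for uniform $\Gamma$. By \eqref{ent} and compactness, the distribution of $\Gamma_t(U)$ given $\cF_{t-1}$ is $\approx$ uniform.

\emph{Step 3: $\Gamma_t$ depends on one coordinate.} Let $U'$ be an independent copy of $U$. Let $U''$ take each coordinate from $U$ or $U'$ according to a fair coin. Write $\Gamma,\Gamma',\Gamma''$ for the three values of $\Gamma_t$. Conditioning reduces entropy, so an entry determined from one of the three sets is determined from $U\cup U'$. Hence
\[
|\{\Gamma,\Gamma',\Gamma''\}|\lesssim\sum_k\kappa_{t,k}(U\cup U').
\]
By Lemma \ref{L4}, the right side has average $2-1/q+o(1)$. The average of $|\{\Gamma,\Gamma'\}|$ is already $2-1/q+o(1)$. So typically $\Gamma''\in\{\Gamma,\Gamma'\}$, and by symmetry
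\[
\Pr[\Gamma''=\Gamma|\cF_{t-1}]\approx\tfrac12(1+1/q).
\]
Let $W_d$ be the total Fourier weight in degree $d$ of the $q$ functions $\one[\Gamma_t=k]$. The probability above equals $\sum_d2^{-d}W_d$. Since $\sum_dW_d=1$ and $W_0\approx1/q$, we get $\sum_{d\ge2}W_d\approx0$.

By Fact \ref{F1}, each $\one[\Gamma_t=k]$ is close to a function of one coordinate. Its mean is $\approx1/q$, so it is close to the indicator of a single value of that coordinate. These $q$ events are disjoint, so they use the same coordinate and distinct values. Thus there are predictable $\iota_t$ and $\varphi_t$ such that typically $\Gamma_t(U)=\varphi_t^{-1}(U_{\iota_t})$.

\emph{Step 4: the indices agree.} From the pair $\{\theta_t,\Gamma_t(U)\}$, remove the elements of $\varphi_t^{-1}(V_{\iota_t})$, unless this would leave it empty. The resulting list is computed from $V$ and $\cF_{t-1}$, and typically contains $\theta_t$. It has two elements only if $\varphi_t(\theta_t)=z_{\iota_t}\ne U_{\iota_t}$. Hence
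\[
H(\theta_t|V,\cF'_{t-1})\lesssim(1-1/q)\Pr[\varphi_t(\theta_t)=z_{\iota_t}],
\]
and \eqref{ent} shows that typically $\varphi_t(\theta_t)=z_{\iota_t}$.

\emph{Step 5: no repetitions.} If $\iota_t$ has occurred before, let $t'$ be the latest earlier occurrence. The map $t\mapsto t'$ is injective. So, with $o(n)$ expected exceptions, every such $t$ satisfies $\theta_t=\varphi_t^{-1}\varphi_{t'}(\theta_{t'})$. The right side is $\cF'_{t-1}$-measurable, so by freshness this equality has conditional probability $\approx1/q$. Hence the expected number of repetitions is $o(n)$.
\end{IEEEproof}

\subsection{Freshness of the small links}\label{S4E}
\begin{lemma}\label{L6}
Every link is fresh.
\end{lemma}
\begin{IEEEproof}
Consider the link $(w,d,\nu)$. Let $\zeta_t=\tilde c_t$ if $d=\col$, and let $\zeta_t=z_{t,\hat a}$ if $d=a$. The chain rule gives
\begin{equation}\label{chain}
\sum_tH(\zeta_t|\zeta^{t-1},\cF_{t-1})-\sum_tI(Y_{1,t};\zeta^t|\cF_{t-1})=H(\zeta^n|\cF_n)\ge0 .
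\end{equation}
We claim that $I(S'_t;\zeta^t|\cF_{t-1})\approx0$. For $d=\col$, the first sum in \eqref{chain} is $o(n)$, because typically $\tilde c_t=c_t$. For $d=a$, it is at most $n\log q_{\hat a}$, while
\[
I(Y_{1,t};\zeta^t|\cF_{t-1})\ge I(S'_t;\zeta^t|\cF_{t-1})+I(\theta_{t,\hat a};\zeta^t|\cF_{t-1},S'_t).
\]
The last term is $\approx\log q_{\hat a}$. Indeed, $\theta_{t,\hat a}$ is a uniform function of $S''_t$, and Lemma \ref{L5} for the large link $\hat a$ recovers it from $\zeta^t$ and $\cF_{t-1}$. This proves the claim.

Thus $S'_t$ is $\approx$ uniform given $\cF_{t-1}$ and $\zeta^t$, which determine $h_d$ at time $t$. So $\theta_{t,(w,d,\nu)}$ is $\approx$ uniform given them. Take $\cF'_t=\cF_t\vee\sigma(\zeta^t)$.
\end{IEEEproof}

\subsection{Deriving a model}\label{S4F}
Lemma \ref{L5} now applies to every link. Let $T_r(i)\ge i$ be the first time $t$ with $\iota_{t,r}=i$. The map $T_r$ is injective where it is finite. Typically in $i$, it is finite and
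\begin{equation}\label{match}
z_{i,r}=\varphi_{t,r}(\theta_{t,r})\quad\text{at }t=T_r(i).
\end{equation}
By injectivity, an event that holds typically at $t$ also holds typically at $t=T_r(i)$.

Each event $\{T_r(i)=t\}$ belongs to $\cF_{t-1}$. The same is true for a composition of two such maps, and for the maximum of two maps or compositions. A maximum is at most two-to-one. For any such map $T$, Lemma \ref{L1} gives the following principle.

\begin{quote}
(P) Suppose that an event $G_i$ is decided before time $T(i)$. Suppose that on $G_i$ one can name, before that time, a value of $S_{T(i)}$ that would contradict a typical statement. Then $G_i$ typically does not occur.
\end{quote}
Indeed, the named value has conditional probability $\approx D^{-2}$. Below, all statements hold typically in $i$, and we omit the argument $i$. To show that two times are equal, we apply (P) to their maximum.

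\emph{Step 1: the links $w$ and $w'$.} Suppose that $T_w\ne T_{w'}$. The earlier time fixes one of $z_w,z_{w'}$ through \eqref{match}. Some value of $S$ at the later time makes the other one violate (L1). So $T_w=T_{w'}$.

The pairs $(\theta_w,\theta_{w'})$ that occur as $S'$ varies are exactly the pairs $(k,k)$ and $(k,k+1)$ with $k\in\ZZ_{q_w}$. They are the edges of a bipartite path. By (P) and (L1), the permutations $\varphi_w,\varphi_{w'}$ at time $T_w$ map every edge to an edge. So they act on the path as the identity or as the reversal. Both preserve labels. Hence $(\xi_w,\eta_w)$ is the label of $S'_{T_w}$.

\emph{Step 2: the small links.} Let $r=(w,d,\nu)$, and compute modulo $q_r$. Suppose that $T_w<T_r$. By (L2), $z_r$ lies in the known set $\xi_w+\sC$, which has fewer than $q_r$ elements. Some value of $S_{T_r}$ with $\eta\ne\nu$ puts $z_r$ outside this set. Suppose that $T_r<T_w$. By \eqref{match}, $z_r$ lies in a known set of at most $C$ elements. Some value of $S_{T_w}$ has $\eta_w\ne\nu$ and $\xi_w$ outside this set, contradicting (L2). So $T_r=T_w$.

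At this common time, (L2) and \eqref{match} give $\varphi_r(\xi)=\xi$ whenever $\eta\ne\nu$. By (P), $\varphi_r$ is the identity. Taking $\nu=\eta_w$, we conclude that
\begin{equation}\label{data}
h_{w,d}\text{ at time }i\text{ equals the datum }h_d\text{ at time }T_w(i).
\end{equation}

\emph{Step 3: the edges.} Let $v=au$ with $u,v\in\cW$. By (L3) and \eqref{data}, the index $z_{\hat a}$ at time $T_u$ and the index $z_{\hat\star}$ at time $T_v$ have equal parity. By \eqref{match}, these indices are fixed by $S''$ at the times $T_{\hat a}(T_u)$ and $T_{\hat\star}(T_v)$. If these times differed, some value at the later one would give the opposite parity. Hence
\begin{equation}\label{edge}
T_{\hat a}(T_u)=T_{\hat\star}(T_v).
\end{equation}

\emph{Step 4: the fixed words.} By \eqref{data}, $h_{w,\col}=c_{T_w}$. Suppose that $w\in E(c_{T_1})$ and $T_w\ne T_1$. Colors are predictable, so this event is decided before the later of the two times. Some value of $S$ at that time gives $\eta_w\ne\eta_1$, contradicting (L4). So $T_w=T_1$ for all $w\in E(c_{T_1})$.

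\emph{Step 5: the model.} For each run of the code, put $X=\{1,\dots,n\}$ and $\gamma(t)=c_t$. Let $a\in\cA$ act by any permutation that extends the partial injection $T_{\hat\star}^{-1}\circ T_{\hat a}$. By \eqref{edge} and induction on the length of $w$, typically $T_w(i)=w\,T_1(i)$ for all $w\in\cW$. By (L4) and Step 4, the point $T_1(i)$ is typically good. Since $T_1$ is injective, the expected defect is $o(1)$. By Lemma \ref{L1}, the expected density tends to $\delta$.

A disjoint union of sufficiently many independent samples of this model has defect and density close to these expectations. Hence $\delta\in\Spec(\Sigma)$, and Theorem \ref{T2} is proved.

\section{Proof of Theorem \ref{T3}}\label{S5}
We must place infinitely many halting conditions inside one local system. Section \ref{S5A} expresses each condition by a local system in which only the colors and the rules vary. Section \ref{S5B} writes the colors as strings along the rows of a tiling. A high density of marked points will force such strings to appear. Sections \ref{S5C} and \ref{S5D} compute the spectrum.

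\subsection{Halting conditions}\label{S5A}
The next fact follows from \cite[Theorems 7.3 and 7.4]{BCLV}, the second of which is proved in \cite{BCV} by strengthening $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. In the language of \cite{BCLV}, the family $\mathcal Q$ consists of the sets that pass all challenges of positive probability of a subgroup test.

\begin{fact}\label{F2}
An algorithm maps each Turing machine $\sT$ to a finite set $\cW$ of words in a finitely generated free group and a family $\mathcal Q$ of subsets of $\cW$, with the following property. Say that a point $x$ of a finite action \emph{passes} if $\{w\in\cW:wx=x\}\in\mathcal Q$. The supremum over finite actions of the fraction of passing points equals one if and only if $\sT$ halts.
\end{fact}

\begin{lemma}\label{L7}
Let $\cA_0$ be a set of six generators, and let $\cW_0$ be the set of reduced words of length at most four. An algorithm maps each Turing machine $\sT$ to a local system over $(\cA_0,\cW_0)$ that has models of arbitrarily small defect if and only if $\sT$ halts.
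\end{lemma}
\begin{IEEEproof}
See Appendix \ref{App}.
\end{IEEEproof}

Let $\Omega$ be a set of bi-infinite sequences over a finite alphabet. It is an \emph{effective subshift} if it is defined by a recursively enumerable list of forbidden words.

\begin{fact}[\cite{DRS,AS}]\label{F3}
For every effective subshift $\Omega$ there are a finite set of Wang tiles and a map from tiles to symbols with the following property. The images of the valid tilings of $\ZZ^2$ are exactly the configurations that are constant along columns and whose rows lie in $\Omega$.
\end{fact}

\subsection{The local system}\label{S5B}
Take machines as in \eqref{pi2}. Replacing $\sT_{k,r}$ by a machine that runs $\sT_{1,r},\dots,\sT_{k,r}$, we may assume that for $r>\alpha$ it fails to halt for all large $k$. Enumerate the pairs $(k_j,r_j)$, $j\ge1$. Let $\Sigma_j$ be the system of Lemma \ref{L7} for $\sT_{k_j,r_j}$, with allowed patterns $\cP_j$ and sets $E_j(\cdot)$. Choose a computable increasing sequence $L_j\ge2$ such that the colors of $\Sigma_j$ can be written as binary strings of length $L_j$. Put
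\[
Q_j=2^jL_j,\qquad\lambda(F)=F+\sum_jL_j\lfloor(F-1)/Q_j\rfloor\quad(F\ge1).
\]
Then $\lambda(F)/F\to2$. So we can compute integers $N_j\ge k_jQ_j$ such that
\begin{equation}\label{Nj}
\lambda(F)\le N_j\ \Longrightarrow\ F+1\le(1/2+1/k_j)N_j .
\end{equation}

The alphabet of $\Omega$ consists of the digits $0,1$, a filler symbol, and \emph{block symbols}. A block symbol has two flags, ``first'' and ``last'', one bit on each \emph{track} $w\in\cW_0$, and a subset of $\cW_0$. A \emph{run} is a word of block symbols in which exactly the first symbol is flagged first and exactly the last is flagged last. For $P\in\cP_j$, the \emph{$j$-block} of $P$ is the run of length $L_j$ whose track $w$ spells $P_w$ and whose symbols all carry the subset $E_j(P_1)$. Let $\Omega$ be the set of sequences such that:
\begin{itemize}
\item[($\Omega$1)] every run is a $j$-block for some $j$;
\item[($\Omega$2)] for every $j$, each window of length $N_j$ with more than $(r_j/2+1/k_j)N_j$ digits $1$ contains a $j$-block.
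\end{itemize}
This is an effective subshift. Take tiles from Fact \ref{F3}.

The system $\Sigma$ has generators $\sh,\sv$ and those of $\cA_0$. Its colors are the tiles, and a tile is marked if its symbol is the digit $1$. The rules at a point $y$ are as follows.
\begin{itemize}
\item[(R1)] $\sh\sv y=\sv\sh y$, and the tiles at $\sh y$ and $\sv y$ fit to the right of and above the tile at $y$.
\item[(R2)] If $y$ has a block symbol, then for each $w\in\cW_0$ the point $wy$ has a block symbol with the same flags. Its bit on track $1$ equals the bit of $y$ on track $w$.
\item[(R3)] If $y$ has a block symbol not flagged last, then $w\sh y=\sh wy$ for each $w\in\cW_0$.
\item[(R4)] If $y$ has a block symbol, then $wy=y$ for each $w$ in its subset.
\end{itemize}
Each equation between points says that a certain word fixes $y$, and whether it is required depends only on the color of $y$. So these rules define a local system.

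\subsection{Upper bound on the density}\label{S5C}
Suppose that a sequence of models has defect tending to zero and density tending to $\delta>\alpha/2$. Choose $j$ such that $\alpha<r_j$, $r_j/2+1/k_j<\delta$, and $\sT_{k_j,r_j}$ does not halt.

For any fixed radius, all but a fraction $o(1)$ of the points have only good points within that radius. By (R1), the tiles around such a point form a valid square. By compactness, the central row segment of any fixed length in a sufficiently large valid square extends to a valid tiling. So, for each fixed $N$, the word read along $y,\sh y,\dots,\sh^{N-1}y$ occurs in $\Omega$ for all but a fraction $o(1)$ of the points $y$.

The average density of ones in windows of length $N_j$ tends to $\delta$. So a fraction of the windows bounded away from zero exceeds the threshold in ($\Omega$2). Hence the set $X_j$ of points at which a $j$-block starts has density bounded away from zero.

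For all but a fraction $o(1)$ of the points $y\in X_j$, and all $w\in\cW_0$, rule (R3) gives $\sh^iwy=w\sh^iy$ for $0\le i<L_j$. By (R2), a run of length $L_j$ starts at $wy$, and its track $1$ equals track $w$ of the block at $y$. By ($\Omega$1), $wy\in X_j$.

Color each point of $X_j$ by track $1$ of its block. Modify the generators in $\cA_0$ on a fraction $o(1)$ of $X_j$ so that they permute $X_j$. By the preceding paragraph and (R4), we obtain models of $\Sigma_j$ with defect $o(1)$. This contradicts Lemma \ref{L7}. Hence $\Spec(\Sigma)\subseteq[0,\alpha/2]$.

\subsection{Construction of models}\label{S5D}
Let $0\le\beta\le\alpha$. Start from the digits $\lfloor\beta i\rfloor-\lfloor\beta(i-1)\rfloor$, $i=1,\dots,F$. For every $j$, insert a segment of length $L_j$ after each digit whose index is divisible by $Q_j$. The segment is a $j$-block if $r_j<\beta$, and consists of fillers otherwise. Such blocks exist, because $\sT_{k_j,r_j}$ halts when $r_j<\beta$. The word has length $N=(2-o(1))F$, so its density of ones tends to $\beta/2$.

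Padded with fillers on both sides, this word lies in $\Omega$, whichever $j$-blocks are used. Condition ($\Omega$1) is clear. For ($\Omega$2), take a window of length $N_j$ with $F'\ge1$ digits. Then $\lambda(F')\le N_j$. By \eqref{Nj}, its number of ones is at most
\[
\beta F'+1\le(\beta/2+1/k_j)N_j .
\]
If this number exceeds the threshold, then $r_j<\beta$ and $F'>N_j/k_j\ge Q_j$. So the window contains an inserted $j$-block.

Only finitely many indices $j$ have blocks in the word. For each, choose a model $X_j$ of $\Sigma_j$ with defect at most $\epsilon$, and put $X=\prod_jX_j$. For $x\in X$, use in every $j$-block the pattern seen from $x_j$ if $x_j$ is good, and any allowed pattern otherwise. Choose a valid tiling for the resulting sequence, and restrict it to an $N\times N$ square above the word. This colors $X\times\ZZ_N\times\ZZ_N$.

Let $\sh$ and $\sv$ be the two cyclic shifts. In a column that belongs to a $j$-block, let the generators of $\cA_0$ act on the coordinate $x_j$. In the other columns, let them act trivially. Rule (R1) fails only on the boundary of the square. Rules (R2)--(R4) hold in a $j$-block whenever all points $wx_j$, $w\in\cW_0$, are good. The defect is therefore $O(1/N+\epsilon)$. So $\beta/2\in\Spec(\Sigma)$, and Theorem \ref{T3} is proved.

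\section{Conclusion}\label{S6}
We have shown that the dominant face of a finite two-way channel can end at any $\Pi_2$ number in $[0,1]$, after an explicit shift, and at no other. In particular, there are individual two-way channels and two-way wiretap channels whose capacity regions have no finite-letter formula and cannot be approximated by any algorithm. The difficulty is caused by adaptation, since the non-adaptive region of the same channels is Shannon's inner bound. In our optimal codes only one user adapts, and it only copies bits that it has received.

Some questions remain open. Our channels have large alphabets, so the result says nothing about the binary multiplying channel or the Gaussian TW-WC. Their sum capacity is the explicit number $A+B$, and it is the shape of the region that cannot be computed. We have not shown that the sum capacity of a single two-way channel can be an uncomputable number.

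\appendices
\section{Proof of Lemma \ref{L7}}\label{App}
Take $\cW$ and $\mathcal Q$ from Fact \ref{F2}. We may enlarge $\cW=\{w_0=1,w_1,\dots,w_k\}$, extending $\mathcal Q$ accordingly, so that it contains the generators and their inverses and is closed under deleting the leftmost letter. For $P\in\{0,\dots,2k\}^{\cW}$, put $N(P)=\{w:P_w=P_1\}$.

The six generators are $s_1,s_2,s_3,J_1,J_2,J_3$. A color is a pair $(p,P)$, where $p\in\{0,\dots,k\}^3$ is called the address. Let $\mathbf e_d$ be the $d$-th unit vector. The rules at a point $y$ of color $(p,P)$ are as follows.
\begin{enumerate}
\item $N(P)\in\mathcal Q$.
\item The point $s_d^{\pm1}y$ has color $(p\pm\mathbf e_d,P)$ whenever this address lies in the cube. If $p_d,p_{d'}<k$, then $s_ds_{d'}y=s_{d'}s_dy$.
\item The point $J_dy$ has a color $(p,P')$ with $P'_1=P_{w_{p_d}}$. If $d'\ne d$ and $p_{d'}<k$, then $J_ds_{d'}y=s_{d'}J_dy$.
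\item If $p_1=p_2=p_3$, then $J_1y=J_2y=J_3y$.
\item If $w_{p_3}=w_{p_1}w_{p_2}$ in the free group, then $J_3y=J_1J_2y$.
\item If $w_{p_1}\in N(P)$, then $J_1y=y$.
\end{enumerate}
These rules use only words of length at most four.

\emph{From actions to models.} Take a finite action on $X$. The graph joining $x$ to each $wx\ne x$, $w\in\cW$, has degree at most $2k$. So it has a proper coloring $\gamma_0$ with $2k+1$ colors. Put $P(x)=(\gamma_0(wx))_w$. Then $N(P(x))=\{w:wx=x\}$. Color $(x,p)$ by $(p,P(x))$, let $s_d$ shift $p_d$ cyclically, and put $J_d(x,p)=(w_{p_d}x,p)$. Rules 2)--6) always hold, and rule 1) holds when $x$ passes. So the defect can be made arbitrarily small if $\sT$ halts.

\emph{From models to actions.} Take models with defect $o(1)$. Each statement below follows from the rules within a bounded distance, and so holds outside a fraction $o(1)$ of the points.

Let $X$ be the set of points with address $(0,0,0)$. By rule 2), the map $(x,p)\mapsto s_1^{p_1}s_2^{p_2}s_3^{p_3}x$ identifies $X\times\{0,\dots,k\}^3$ with the model. Under this identification, $s_d$ increases $p_d$ when $p_d<k$, and $P=P(x)$ does not depend on $p$.

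By rule 3), $J_d(x,p)=(\pi(x),p)$ for a map $\pi$ that depends only on $d$ and $p_d$. By rule 4), it depends only on the word $w=w_{p_d}$, and we call it $\pi_w$. Rule 6) gives $\pi_1=\mathrm{id}$. Rule 5) gives $\pi_{uv}=\pi_u\pi_v$ whenever $u,v,uv\in\cW$. Modify $\pi_a$, for each generator $a$, on a fraction $o(1)$ of $X$ so that it is a permutation. In the resulting action, $wx=\pi_w(x)$ for $w\in\cW$.

If $w\in N(P(x))$, then $wx=x$ by rule 6). Otherwise rule 3) gives $P(wx)_1=P(x)_w\ne P(x)_1$, so $wx\ne x$. By rule 1), $x$ passes. Thus the fraction of passing points tends to one, and $\sT$ halts.

\end{document}
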